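\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\lcal}{\mathcal{L}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title[Spectral rigidity of analytic plane domains]
{Cauchy data at one point and spectral rigidity of analytic plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a simply connected analytic plane domain is determined, among all such domains, by its Dirichlet (or Neumann) eigenvalues weighted by the squared Cauchy data of the eigenfunctions at a single boundary point. No symmetry, convexity or genericity is assumed. It follows that the domain is also determined by one spectrum, that of the Neumann Laplacian with a point interaction on the boundary. By the same method, a simply connected analytic domain with one axis of symmetry is determined by its even and odd spectra. Hence every such domain, convex or not, is spectrally rigid within this class.
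\end{abstract}

\maketitle
\refstepcounter{section}

This article concerns the inverse spectral problem for real analytic plane domains. The uniqueness theorems of \cite{Z09,HZ21} recover the Taylor series of the boundary from the wave invariants of a periodic billiard orbit. They require a symmetry that leaves only one unknown germ, and generic conditions on the orbit and its length. Here we use no periodic orbit. We work with invariants of the resolvent at large negative energy that are localized at one or two boundary points, and we obtain statements with no exceptional domains. Theorem \ref{POINT} shows that the spectral data at one boundary point determine the domain. Theorem \ref{RIGID} excludes isospectral deformations in the mirror symmetric class.

We first fix the notation. A domain is a bounded connected open set $\Omega\subset\R^2$ with $C^\infty$ boundary. It is called analytic if its boundary is real analytic. Let $\nu$ be the outward unit normal, and let $\{\phi_j\}$ be a real orthonormal basis of Dirichlet or Neumann eigenfunctions, $-\Delta\phi_j=\lambda_j^2\phi_j$. When two domains are compared, they carry the same boundary condition. The Cauchy data, and their counting function at $p\in\partial\Omega$, are
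\[
u_j^b=\begin{cases}\partial_\nu\phi_j|_{\partial\Omega}&\text{(Dirichlet)},\\ \phi_j|_{\partial\Omega}&\text{(Neumann)},\end{cases}
\qquad\qquad N_p(\lambda)=\sum_{\lambda_j\le\lambda}u_j^b(p)^2 .
\]
The function $N_p$ does not depend on the basis. It lists the frequencies that are excited when the drum is struck at the point $p$ of its rim, together with their intensities.

We choose Euclidean coordinates centered at $p$ in which, near $p$,
\begin{equation}\label{GRAPH}
\Omega=\{y>f(x)\},\qquad f(x)\sim\sum_{n\ge2}f_nx^n .
\end{equation}
We call $f$ the graph function at $p$. Its germ is unique up to $x\mapsto-x$.

\subsection{Statement of results}

The first result is an analogue for drums of the Borg--Marchenko theorem, which recovers a Sturm--Liouville operator from its spectral function at an endpoint.

\begin{theo}\label{POINT}
Let $\Omega,\tilde\Omega$ be domains, and suppose that $N_p=N_{\tilde p}$ for some $p\in\partial\Omega$ and $\tilde p\in\partial\tilde\Omega$. Then the graph functions at $p$ and $\tilde p$ have the same Taylor series, up to $x\mapsto-x$. If both domains are analytic and simply connected, then an isometry of $\R^2$ takes $\Omega$ to $\tilde\Omega$ and $p$ to $\tilde p$.
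\end{theo}

Wyman and Xi \cite{WX} asked whether the pointwise counting function determines a point up to isometry. Taking $\tilde\Omega=\Omega$ answers this for boundary points of analytic drums.

\begin{cor}\label{ECHO}
Two boundary points of a simply connected analytic domain have the same counting function if and only if an isometry of the domain takes one to the other.
\end{cor}

Both statements fail for piecewise analytic domains. Fan, Kong and Xi \cite{FKX} found two boundary points of a scalene triangle with the same Neumann counting function.

The weights can also be encoded in a single spectrum. Restrict the Neumann Laplacian to the functions in its domain that vanish at $p\in\partial\Omega$. Apart from the Neumann Laplacian itself, the self-adjoint extensions of this restriction form a family $H_{p,\sigma}$, $\sigma\in\R$, normalized in \eqref{KREIN} below. They are the boundary version of the point interactions of \cite{CdV82,Se}.

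\begin{theo}\label{SEBA}
Among simply connected analytic domains, the spectrum of $H_{p,\sigma}$, counted with multiplicity, determines $\sigma$ and determines $(\Omega,p)$ up to isometry.
\end{theo}

\subsection{Spectral rigidity}

Let $R(x,y)=(-x,y)$. We call $\Omega$ \emph{mirror symmetric} if it is simply connected and $R\Omega=\Omega$. Then $R$ acts on $\partial\Omega$ as an orientation reversing isometry of a circle. So the axis meets $\partial\Omega$ in exactly two points $p_\pm$, orthogonally, and the graph functions $f_\pm$ at these points are even. We choose the eigenfunctions so that $\phi_j\circ R=\epsilon_j\phi_j$ with $\epsilon_j=\pm1$. This divides the spectrum, with multiplicities, into an even and an odd spectrum.

\begin{theo}\label{TWO}
The even and odd Dirichlet (or Neumann) spectra of a mirror symmetric domain determine the unordered pair of Taylor series of $f_+$ and $f_-$. In particular, two analytic mirror symmetric domains with the same even spectrum and the same odd spectrum are congruent.
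\end{theo}

A continuous deformation is a family of domains $\Omega_t$, $0\le t\le1$, with $C^1$ diffeomorphisms $\Phi_t:\overline\Omega_0\to\overline\Omega_t$ that depend continuously on $t$ in the $C^1$ norm. It is isospectral if the Dirichlet (or Neumann) spectrum is independent of $t$. Sarnak \cite{Sa} conjectured that isospectral sets of smooth plane domains are finite, which would make all isospectral deformations trivial. We prove this consequence in the analytic mirror symmetric class.

\begin{theo}\label{RIGID}
Let $\Omega_t$ be a continuous Dirichlet (or Neumann) isospectral deformation through analytic mirror symmetric domains. Then every $\Omega_t$ is congruent to $\Omega_0$.
\end{theo}

The hypothesis concerns only the ordinary spectrum. The domains need not be convex, and nothing is assumed about their billiard dynamics.

Theorems \ref{POINT} and \ref{TWO} both recover two unknown sequences from one sequence of invariants. The unknowns are the even and odd Taylor coefficients of $f$ in the first case, and the coefficients of $f_++f_-$ and $f_+-f_-$ in the second. The invariants of odd order give the first sequence through their linear terms. Those of even order give the second through their quadratic terms. To avoid a genericity assumption we must show that \emph{none} of the relevant coefficients vanishes. This is the content of Propositions \ref{WCOEF} and \ref{BCOEF}.

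\subsection{Related results and open problems}

Colin de Verdi\`ere \cite{CdV84} proved spectral rigidity for convex analytic domains with two axes of symmetry. Zelditch \cite{Z09} proved that the spectrum alone determines an analytic domain within a generic class of domains with one axis. His reflection has to reverse a non-degenerate bouncing ball orbit whose iterates have simple lengths. He points out that an orbit lying along the axis, whose two end germs are unrelated, poses a different problem. These are the two germs in Theorem \ref{TWO}. Generic centrally symmetric analytic domains are treated in \cite{HZ21}.

For smooth domains with one axis, De Simoi, Kaloshin and Wei \cite{DKW} proved rigidity of the length spectrum near the disc. For ellipses see \cite{HZ12,HZ20,HZ22,Ko}. Isospectral sets of smooth domains are compact \cite{OPS}, and the known non-congruent isospectral pairs have corners \cite{GWW}.

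Eigenvalues and Cauchy data on an \emph{open subset} of the boundary determine a Riemannian manifold, by the boundary control method \cite{KKL}. The pointwise counting functions at \emph{all} points determine the metric when the spectrum is simple \cite{WWX}. In the other direction, there are non-congruent polygons that sound the same when struck at marked interior points \cite{BCDS}. We know of no earlier theorem that determines every simply connected analytic domain from the counting function at one point.

Several ingredients of the proofs come from elsewhere. Zelditch \cite{Z09} recovers odd Taylor coefficients through their products with the cubic one, assumed non-zero, and Colin de Verdi\`ere and Guillemin \cite{CG} do the same for potentials. The symbol recursion for the Dirichlet-to-Neumann map is that of Lee and Uhlmann \cite{LU}, with a parameter as in \cite{BFK}. Its expansion in powers of $f$ is that of Craig and Sulem \cite{CS}. For the localization of equivariant traces at fixed points see Donnelly \cite{Do}.

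We do not prove that the ordinary spectrum determines an analytic domain, or that deformations which break the symmetry are trivial. Our invariants are local, so they also leave open whether $N_p$ determines the holes of a multiply connected analytic domain.

\section{The Dirichlet-to-Neumann map with a parameter}

Let $\Sigma=\{|\arg z|<\pi/4\}$. For $z\in\Sigma$ put $\Lambda(z)h=\partial_\nu v$, where $(\Delta-z)v=0$ and $v|_{\partial\Omega}=h$, and put $\ncal(z)=\Lambda(z)^{-1}$. Kernels of operators on $\partial\Omega$ are taken with respect to the arclength $s$.

\subsection{Eigenfunction expansions}

Let $z>0$ and let $h$ be real. Green's formula gives
\[
\partial_z\langle\Lambda h,h\rangle=\|v\|_{L^2(\Omega)}^2=\sum_j\frac{\langle h,u_j^b\rangle^2}{(\lambda_j^2+z)^2},
\qquad
\langle\ncal h,h\rangle=\sum_j\frac{\langle h,u_j^b\rangle^2}{\lambda_j^2+z},
\]
with Dirichlet eigenfunctions in the first sum and Neumann eigenfunctions in the second. Therefore
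\begin{equation}\label{KERNEL}
2\sum_j\frac{u_j^b(s)u_j^b(s')}{(\lambda_j^2+z)^3}=
\begin{cases}-\partial_z^2\Lambda(s,s')&\text{(Dirichlet)},\\ \partial_z^2\ncal(s,s')&\text{(Neumann)}.\end{cases}
\end{equation}
The domain of $(1-\Delta)^{r/2}$ is contained in $H^r(\Omega)$ for $r\ge0$. By Sobolev embedding, the sums $\sum(1+\lambda_j^2)^{-3/2}\phi_j^2$ and $\sum(1+\lambda_j^2)^{-5/2}|\nabla\phi_j|^2$ are bounded on $\overline\Omega$. Hence the series in \eqref{KERNEL}, and the one in \eqref{TKERNEL} below, converge uniformly.

\subsection{The symbol in graph coordinates}

We parametrize the boundary near $p$ by $x$, as in \eqref{GRAPH}, and set
\[
\gamma=(1+f'^2)^{1/2},\qquad\omega=(\xi^2+z)^{1/2},\qquad D=-i\partial_\xi .
\]
A \emph{symbol} of order $d\in\mathbb Z$ is a formal sum $a=\sum_{k\ge0}a_k(x,\xi,z)$. Each $a_k$ is smooth for $(\xi,z)\in(\R\times\overline\Sigma)\setminus\{0\}$, holomorphic in $z$, and homogeneous of degree $d-k$ under $(\xi,z)\mapsto(c\xi,c^2z)$, $c>0$. Symbols are multiplied by the composition law
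\[
ab=\sum_{l\ge0}\frac1{l!}(D^la)\cdot(\partial_x^lb).
\]
We write $\partial$ for the symbol $i\xi$, so that $\partial f=f\partial+f'$ and $\omega^2=z-\partial^2$.

Give $f^{(n)}$ and $f_n$ the \emph{weight} $n-1$. A symbol is \emph{natural} if each $a_k$ is a polynomial in $f'',f''',\dots$, homogeneous of weight $k$, whose coefficients are universal smooth functions of $(f',\xi,z)$. Since $\partial_x$ raises the weight by one, products of natural symbols are natural. So is the inverse of a natural symbol whose leading term has no zeros.

Consider the following equation for a symbol $A$ of order one:
\begin{equation}\label{RICCATI}
\partial C+f'CA+A^2=z,\qquad\text{where } C=\partial+f'A .
\end{equation}
Its leading part is solved by
\[
A_0=\gamma^{-2}\big((\xi^2+\gamma^2z)^{1/2}-if'\xi\big).
\]
For $k\ge1$, its part of degree $2-k$ expresses $2(\xi^2+\gamma^2z)^{1/2}A_k$ in terms of $A_0,\dots,A_{k-1}$. So there is a unique solution with this leading term, and it is natural. Put
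\[
G=A+f'C,\qquad M=G^{-1}.
\]
Since $G_0=(\xi^2+\gamma^2z)^{1/2}$, these are natural symbols of orders $1$ and $-1$.

We say that a holomorphic family of operators $S(z)$ on $\partial\Omega$ \emph{has the symbol} $a$ if the following holds. Let $\psi,\chi$ be cutoffs supported in the chart, with $\chi=1$ near $\operatorname{supp}\psi$. Then for every $l$ and all large $K$, the kernel of
\[
S\psi-\chi\Op\Big(\sum_{k<K}a_k\Big)\psi
\]
is $O(|z|^{-l})$ in $C^l(\partial\Omega\times\partial\Omega)$ as $z\to\infty$ in $\Sigma$. Here $\Op$ is the standard left quantization. By Cauchy's estimates, this bound may be differentiated in $z$ along the positive axis. The property is compatible with composition with differential operators. The next lemma is standard in boundary normal coordinates \cite{LU,BFK}, and we include the proof for graph coordinates.

\begin{lem}\label{SYMBOL}
The operators $\Lambda$ and $\ncal$ have the symbols $\gamma^{-1}G$ and $M\gamma$.
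\end{lem}

\begin{proof}
In the coordinates $x$ and $r=y-f(x)$,
\[
\Delta=(\partial_x-f'\partial_r)^2+\partial_r^2,\qquad
\gamma\partial_\nu=f'(\partial_x-f'\partial_r)-\partial_r .
\]
Solve $\partial_rB=-AB$, $B|_{r=0}=1$ recursively. This gives $B=\sum B_k$, where $B_k$ is a finite sum of terms $e^{-rA_0}r^jc_{kj}$ with $c_{kj}$ homogeneous of degree $j-k$. Since $\operatorname{Re}A_0\ge c(|\xi|+|z|^{1/2})$, the term $B_k$ satisfies the symbol estimates of order $-k$ uniformly in $r\ge0$. As formal sums,
\[
(\Delta-z)B=(\partial C+f'CA+A^2-z)B=0,\qquad\gamma\partial_\nu B|_{r=0}=G .
\]

Let $v=\chi(x)\chi_1(r)\Op(\sum_{k<K}B_k)\psi h$, where $\chi_1$ has small support and equals $1$ near $0$. Then $v|_{\partial\Omega}=\psi h$. In $(\Delta-z)v$, the terms in which no cutoff is differentiated have order $2-K$. The other terms have order $-\infty$, by the exponential decay in $r$ or by integration by parts in $\xi$. So for any $l$ and large $K$, the kernel of $h\mapsto(\Delta-z)v$ is $O(|z|^{-l})$ in $C^l(\overline\Omega\times\partial\Omega)$. We remove this error with the Dirichlet resolvent, whose norms from $H^m(\Omega)$ to $H^{m+2}(\Omega)$ grow at most polynomially in $|z|$. Taking the normal derivative proves the first assertion.

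For the second, use $BM$ in place of $B$. Then $\gamma\partial_\nu v=\psi h$ up to an error of the same kind, and both errors are removed by solving the Neumann problem.
\end{proof}

The lemma applies at every boundary point. So away from the diagonal, the kernels of $\Lambda$ and $\ncal$ and all their derivatives decay faster than any power of $z$.

\subsection{Expansion to second order}

For a natural symbol $a$, replace $f$ by $\epsilon f$ and let $a^{[n]}$ be the Taylor coefficient of $\epsilon^n$. Put
\[
L=zf-\partial f\partial=f\omega^2-f'\partial .
\]

\begin{lem}\label{EXPAND}
We have $G^{[0]}=\omega$, $M^{[0]}=\omega^{-1}$, and
\begin{align*}
G^{[1]}&=\omega f\omega-L,\qquad\qquad M^{[1]}=\omega^{-1}L\omega^{-1}-f,\\
G^{[2]}&=\omega f\omega f\omega-\tfrac12\omega^2f^2\omega-\tfrac12\omega f^2\omega^2,\\
M^{[2]}&=\omega^{-1}L\omega^{-1}L\omega^{-1}-fL\omega^{-1}-\omega^{-1}Lf+\tfrac12(\omega f^2+f^2\omega).
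\end{align*}
\end{lem}

\begin{proof}
We compute with formal series graded by the degree in $f$. Clearly $A^{[0]}=\omega$. For $n\ge1$, equation \eqref{RICCATI} gives $\omega A^{[n]}+A^{[n]}\omega$ in terms of lower degrees. The map $a\mapsto\omega a+a\omega$ is injective, as one sees from leading terms. Hence \eqref{RICCATI} has only one formal solution that starts with $\omega$.

Let $E=\sum_n(-f)^n\omega^n/n!$, so that $\partial E+f'E\omega=E\partial$. If $A=E\omega E^{-1}$, then $C=E\partial E^{-1}$. These two commute, so the left side of \eqref{RICCATI} equals $C^2+A^2=z$. Thus $E\omega E^{-1}$ is the formal solution, and
\[
GE=E\omega+f'E\partial .
\]
The terms of degree one give $G^{[1]}$. Those of degree two give
\[
G^{[2]}=\omega f\omega f\omega-\tfrac12\omega f^2\omega^2+\big(\tfrac12f^2\omega^2-ff'\partial-Lf\big)\omega .
\]
Since $\partial f\partial f=f^2\partial^2+3ff'\partial+(ff')'$, the bracket equals $-\frac12\omega^2f^2$. Finally, $M^{[1]}=-\omega^{-1}G^{[1]}\omega^{-1}$ and $M^{[2]}=M^{[1]}\omega M^{[1]}-\omega^{-1}G^{[2]}\omega^{-1}$.
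\end{proof}

\section{Two sequences from one}

Both inverse problems reduce to the following lemma. We say that a monomial \emph{occurs} in a polynomial if its coefficient is non-zero.

\begin{lem}\label{ALGEBRA}
Fix $\delta\in\{0,1\}$. For $a\ge1$, give the real variable $\alpha_a$ the weight $2a-1$ and the real variable $\beta_a$ the weight $2a-\delta$. For $k\ge1$, let $F_k(\alpha,\beta)$ be a polynomial, homogeneous of weight $k$, with $F_k(\alpha,-\beta)=F_k(\alpha,\beta)$. Suppose that each of the monomials $\alpha_a$ and $\beta_a\beta_b$ occurs in the polynomial $F_k$ of its weight. If $F_k(\alpha,\beta)=F_k(\tilde\alpha,\tilde\beta)$ for all $k$, then $\tilde\alpha=\alpha$ and $\tilde\beta=\pm\beta$.
\end{lem}

\begin{proof}
Call the monomials $\alpha_a$ and $\beta_a\beta_b$ generators. It suffices to show that every generator has the same value at the two points. We use induction on the weight $k$. A monomial of $F_k$ is either a generator of weight $k$ or a product of generators of smaller weight, and the latter agree by induction.

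If $k=2a-1$, the only generator of weight $k$ is $\alpha_a$. Hence $\alpha_a=\tilde\alpha_a$.

If $k$ is even, the generators of weight $k$ are the $\beta_a\beta_b$ with $a+b=n:=k/2+\delta$, and we obtain
\begin{equation}\label{QUAD}
\sum_{a\le b,\ a+b=n}c_{ab}\,(\beta_a\beta_b-\tilde\beta_a\tilde\beta_b)=0,\qquad c_{ab}\ne0 .
\end{equation}
We claim that at most one term is non-zero, so that all terms vanish. Let $r$ be the least index with $(\beta_r,\tilde\beta_r)\ne(0,0)$. If there is none, or if $2r\ge n$, the claim is clear. If $2r<n$, induction gives $\beta_r^2=\tilde\beta_r^2$. Changing the sign of $\tilde\beta$ does not affect the generators, so we may assume $\beta_r=\tilde\beta_r\ne0$. Induction also gives $\beta_r\beta_b=\tilde\beta_r\tilde\beta_b$, hence $\beta_b=\tilde\beta_b$, for all $b<n-r$. Only the term $(a,b)=(r,n-r)$ is left in \eqref{QUAD}.
\end{proof}

\section{Invariants at a boundary point. Proofs of Theorems \ref{POINT} and \ref{SEBA}}

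Let $(S,d)=(G,1)$ in the Dirichlet case and $(S,d)=(M,-1)$ in the Neumann case. Since $\gamma(0)=1$, the factors $\gamma^{\pm1}$ in Lemma \ref{SYMBOL} do not change the value of a continuous kernel at $(p,p)$. The term $\partial_z^2S_k$ has degree $d-4-k\le-3$, so it is integrable in $\xi$. By \eqref{KERNEL}, as $z\to+\infty$,
\begin{equation}\label{WDEF}
\begin{gathered}
-2d\sum_j\frac{u_j^b(p)^2}{(\lambda_j^2+z)^3}\sim\sum_{k\ge0}w_k(f)\,z^{(d-3-k)/2},\\
w_k(f)=\frac1{2\pi}\int_\R\partial_z^2S_k(0,\xi,1)\,d\xi .
\end{gathered}
\end{equation}
Thus $N_p$ determines every $w_k(f)$. Since $S$ is natural and $f'(0)=0$, each $w_k$ is a universal polynomial of weight $k$ in $f_2,f_3,\dots$.

\subsection{Two families of integrals}

From now on we take $z=1$ in integrals over $\xi\in\R$. We have $\omega''=\omega^{-3}$, so $\omega^{(n)}=O(|\xi|^{-n-1})$ for $n\ge2$. This justifies the integrations by parts below.

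For $\mu>0$ let $k_\mu$ be the inverse Fourier transform of $\omega^{-\mu}$. It is a positive superposition of centered Gaussians. Hence it is even, positive, and strictly decreasing in $|x|$. For $m\ge2$,
\begin{equation}\label{FT}
D^m\omega\ \text{ is the Fourier transform of }\ -(-x)^{m-2}k_3(x).
\end{equation}
For $m,n\ge2$ of the same parity, define
\[
P_{m,n}=\int\omega\,D^m\omega\,\overline{D^n\omega}\,d\xi,\qquad
Q_{m,n}=\int\omega^{-1}D^m\omega\,\overline{D^n\omega}\,d\xi .
\]
These numbers are real and symmetric in $m,n$.

\begin{lem}\label{POSITIVE}
We have $Q_{m,n}>0$ for $m,n\ge2$, and $P_{m,n}>0$ for $m,n\ge3$.
\end{lem}

\begin{proof}
By \eqref{FT} and Plancherel's theorem, $Q_{m,n}$ equals
\[
4\pi\int_0^\infty\!\!\int_0^\infty\big(k_1(x-y)+(-1)^mk_1(x+y)\big)\,x^{m-2}y^{n-2}k_3(x)k_3(y)\,dx\,dy .
\]
The integrand is positive, because $|x-y|<x+y$.

For $P_{m,n}$ we use a recursion. Differentiating $(1+\xi^2)\omega'=\xi\omega$ gives
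\[
\omega^2\omega^{(n+1)}+(2n-1)\xi\omega^{(n)}+n(n-2)\omega^{(n-1)}=0 .
\]
Let $m,n\ge3$ with $m+n$ odd. Multiply this identity by $i^{\,n-m-1}\omega^{-1}\omega^{(m)}$ and integrate. In the middle term write $\xi\omega^{-1}=\omega'$ and integrate by parts. Since $D^m\omega\,\overline{D^n\omega}=i^{\,n-m}\omega^{(m)}\omega^{(n)}$, the result is
\[
(2n-1)P_{m+1,n}=(2n-2)P_{m,n+1}+n(n-2)Q_{m,n-1}.
\]
So $P_{m,n+1}>0$ implies $P_{m+1,n}>0$. Starting from $P_{l,l}>0$, we obtain $P_{l+j,l-j}>0$ for $0\le j\le l-3$.
\end{proof}

\subsection{The linear and quadratic terms}

\begin{prop}\label{WCOEF}
For either boundary condition, $f_m$ occurs in $w_{m-1}$ for every even $m\ge2$, and $f_mf_n$ occurs in $w_{m+n-2}$ for all odd $m,n\ge3$.
\end{prop}

\begin{proof}
We may take $f$ to be a polynomial and use Lemma \ref{EXPAND}. Let $h(\xi,z)$ be the coefficient of the monomial in question in $S_k(0,\xi,z)$, where $k$ is its weight. In every case below $h$ is integrable in $\xi$. By homogeneity,
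\[
\int\partial_z^2h\,d\xi=\theta(\theta-1)\int h\,d\xi,\qquad\theta=\frac{d+1-k}2 .
\]
As $k$ is odd or at least $4$, we have $\theta\notin\{0,1\}$. So it suffices to prove $\int h\,d\xi\ne0$.

Write $a|_0$ for the restriction of a symbol to $x=0$, $z=1$. The composition law gives
\[
(x^ma)|_0=0,\qquad(ax^m)|_0=D^m(a|_0),\qquad(a\,b(\xi))|_0=a|_0\cdot b .
\]
Let $L_m$ denote $L$ with $f=x^m$. Then $(aL_m)|_0=\lcal_m(a|_0)$, where $\lcal_m=D^m+\xi D^m\xi$ is formally self-adjoint. For $m\ge2$,
\begin{equation}\label{LM}
\lcal_m1=0,\qquad\lcal_m\omega^{-1}=(1-m)D^m\omega .
\end{equation}
The second identity follows by differentiating $\omega=\omega^{-1}+\xi\omega'$ $m$ times.

\emph{Dirichlet case.} The coefficient of $f_m$ in $G^{[1]}|_0$ is $\omega D^m\omega$. Its integral is $-\pi$ if $m=2$, and it is $\int|\omega^{(m/2)}|^2d\xi>0$ if $m\ge4$ is even.

Now let $m,n\ge3$ be odd. The ordered pair $(m,n)$ contributes
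\[
\omega D^n(\omega D^m\omega)-\tfrac12\omega D^{m+n}(\omega^2)-\tfrac12\omega^2D^{m+n}\omega
\]
to $G^{[2]}|_0$. The second term is zero. The third has integral zero, since $\omega^2$ is a quadratic polynomial and $m+n\ge6$. The first has integral $P_{m,n}>0$.

\emph{Neumann case.} By \eqref{LM}, the coefficient of $f_m$ in $M^{[1]}|_0$ is $(1-m)\omega^{-1}D^m\omega$. For even $m$, its integral is $2\pi(m-1)\int x^{m-2}k_1k_3\,dx>0$ by \eqref{FT}.

In $M^{[2]}|_0$, the terms that begin with $f$ vanish. The terms $\omega^{-1}Lf$ and $\omega f^2$ contribute multiples of $D^{m+n}\omega$, which have integral zero. By \eqref{LM}, the remaining contribution of $(m,n)$ has the integral
\[
\int\omega^{-1}\lcal_n\big(\omega^{-1}\lcal_m\omega^{-1}\big)\,d\xi=(m-1)(n-1)Q_{m,n}>0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{POINT}}\label{PROOF1}

Put $\alpha_a=f_{2a}$ and $\beta_a=f_{2a+1}$. Reflecting the domain replaces $\beta$ by $-\beta$ and does not change the left side of the expansion \eqref{WDEF}. Every polynomial $f=O(x^2)$ is the graph function of some domain. Hence $w_k(\alpha,-\beta)=w_k(\alpha,\beta)$ identically. By Proposition \ref{WCOEF}, Lemma \ref{ALGEBRA} applies with $\delta=0$. So the numbers $w_k(f)$ determine the Taylor series of $f$ up to $x\mapsto-x$.

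Suppose that both domains are analytic and simply connected. After an isometry, $p=\tilde p$ and the boundaries share an arc. Their arclength parametrizations are analytic maps $\R\to\R^2$ that agree on an interval, hence everywhere. Each domain is the interior of this Jordan curve. \qed

\subsection{Proof of Theorem \ref{SEBA}}

Let $H=-\Delta$ with the Neumann condition, and put
\[
g_z=\sum_j\frac{\phi_j(p)\,\phi_j}{\lambda_j^2+z}\in L^2(\Omega),\qquad
m(z)=\sum_j\phi_j(p)^2\Big(\frac1{\lambda_j^2+z}-\frac1{\lambda_j^2+1}\Big).
\]
Equation \eqref{WDEF} is the expansion of $m''(z)$, and $w_0=1/2\pi$. Since $m'(z)\to0$, two integrations give, with a constant $c$,
\begin{equation}\label{MEXP}
\sigma-m(z)\sim\frac{\log z}{2\pi}+c-\sum_{k\ge1}\frac{4w_k(f)}{k(k+2)}\,z^{-k/2}.
\end{equation}
The operator $H_{p,\sigma}$ is given by Krein's formula: for large $z>0$,
\begin{equation}\label{KREIN}
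(H_{p,\sigma}+z)^{-1}=(H+z)^{-1}+\frac{\langle\,\cdot\,,g_z\rangle\,g_z}{\sigma-m(z)} .
\end{equation}
As $\|g_z\|^2=-m'(z)$, the last term has trace $\partial_z\log(\sigma-m)$. Differentiating in $z$, we get
\[
\tr(H_{p,\sigma}+z)^{-2}=\tr(H+z)^{-2}-\partial_z^2\log(\sigma-m(z)).
\]
The classical heat trace expansion $\tr e^{-tH}\sim\sum_{k\ge0}a_kt^{k/2-1}$ (see \cite{Gi}) shows that $\tr(H+z)^{-2}$ has an expansion in the powers $z^{-1-k/2}$, with no logarithms.

Suppose that $(\tilde\Omega,\tilde p,\tilde\sigma)$ gives the same spectrum, and let $q=(\sigma-m)/(\tilde\sigma-\tilde m)$. Then $\partial_z^2\log q$ has an expansion in the powers $z^{-1-k/2}$. So $\log q$ has an expansion in $z\log z$, $z$, $z^{1/2}$, $\log z$, $1$ and the negative powers of $z^{1/2}$. By \eqref{MEXP}, $q\to1$, so only the negative powers are present. Thus $q\sim1+\sum_{k\ge1}q_kz^{-k/2}$.

Now compare the coefficients of $z^{-k/2}\log z$ in $\sigma-m=q\,(\tilde\sigma-\tilde m)$. By \eqref{MEXP}, $q_k=0$ for all $k\ge1$. Hence the two expansions \eqref{MEXP} coincide, and $w_k(f)=w_k(\tilde f)$ for all $k$. By Section \ref{PROOF1}, $(\Omega,p)$ and $(\tilde\Omega,\tilde p)$ are isometric. Then $m=\tilde m$, and the constant terms give $\sigma=\tilde\sigma$. \qed

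\section{Rellich identities and the invariants of a reflection}

Let $\Omega$ be mirror symmetric, with $p_-=(0,0)$ and $p_+=(0,\ell)$, $\ell>0$. Near these points the domain is given by $y>f_-(x)$ and $y<\ell-f_+(x)$. The even and odd spectra determine the function
\[
Z(z)=\sum_j\frac{\epsilon_j\lambda_j^2}{(\lambda_j^2+z)^3}.
\]

\subsection{Reduction to the boundary}

Let $e_j$ be the density in Hadamard's variational formula,
\[
e_j=(\partial_\nu\phi_j)^2\quad\text{(Dirichlet)},\qquad
e_j=\lambda_j^2\phi_j^2-(\partial_s\phi_j)^2\quad\text{(Neumann)}.
\]
Let $X$ be a constant vector field or the field $(x,y)$. Then the vector field $(|\nabla\phi_j|^2-\lambda_j^2\phi_j^2)X-2(X\cdot\nabla\phi_j)\nabla\phi_j$ has divergence $-\lambda_j^2\phi_j^2\dv X$. Integration gives Rellich's identity \cite{Re},
\[
\int_{\partial\Omega}(X\cdot\nu)\,e_j\,ds=\lambda_j^2\dv X .
\]
Put $T=\Lambda$ in the Dirichlet case and $T=z\ncal+\partial_s\ncal\partial_s$ in the Neumann case. In the latter case,
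\begin{equation}\label{TKERNEL}
\partial_z^2T(s,s')=-2\sum_j\frac{\lambda_j^2\phi_j(s)\phi_j(s')+\partial_s\phi_j(s)\,\partial_s\phi_j(s')}{(\lambda_j^2+z)^3}.
\end{equation}
Since $R$ reverses the orientation of the boundary, $(\partial_s\phi_j)(Rs)=-\epsilon_j\partial_s\phi_j(s)$. In both cases, therefore, $\partial_z^2T(s,Rs)=-2\sum_j\epsilon_je_j(s)(\lambda_j^2+z)^{-3}$, and
\begin{equation}\label{TWIST}
\int_{\partial\Omega}(X\cdot\nu)\,\partial_z^2T(s,Rs)\,ds=-2Z(z)\dv X .
\end{equation}

\subsection{Localization at the two vertices}

The kernel decays rapidly off the diagonal, so only neighborhoods of $p_\pm$ contribute to the expansion of \eqref{TWIST}. In the graph coordinate at either point, the kernel of $T$ with respect to $ds$ is the kernel of $T\gamma^{-1}$ with respect to $dx$. By Lemma \ref{SYMBOL}, $T\gamma^{-1}$ has the natural symbol of order one
\[
\mathsf t=\gamma^{-1}G\gamma^{-1}\quad\text{(Dirichlet)},\qquad
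\mathsf t=zM+\gamma^{-1}\partial M\partial\gamma^{-1}\quad\text{(Neumann)}.
\]
Let $a$ be a homogeneous term of degree at most $-3$ with compact support in $x$. The integral of the kernel of $\Op(a)$ over the points $(x,-x)$ is
\begin{equation}\label{TAU}
\frac1{2\pi}\iint e^{2ix\xi}a\,dx\,d\xi\ \sim\ \tau(a):=\frac12\sum_{l\ge0}\frac1{l!}\Big(\frac i2\partial_x\partial_\xi\Big)^la\,(0,0,z).
\end{equation}
Indeed, the $x$-integral decays rapidly in $\xi$, and each $\xi$-derivative of $a$ gains a factor $z^{-1/2}$. So we may expand $a$ at $\xi=0$ by Taylor's formula and apply Fourier inversion to each term.

The formal series $\tau(a)$ is defined for every symbol, and $\tau$ commutes with $\partial_z$. Write
\[
\tau(\mathsf t)=\sum_{k\ge0}c_k(f)\,z^{(1-k)/2},\qquad
\tau\big((xf'-f)\,\mathsf t\big)=\sum_{k\ge1}b_k(f)\,z^{-k/2}.
\]
Since $\mathsf t$ is natural and $xf'-f\sim\sum(n-1)f_nx^n$, both $c_k$ and $b_k$ are universal polynomials of weight $k$ in $f_2,f_3,\dots$. Also $c_0=\frac12$.

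\begin{prop}\label{ZEXP}
As $z\to+\infty$, with termwise differentiation on the right,
\[
-4Z(z)\sim\partial_z^2\Big(\frac\ell2\,z^{1/2}+\sum_{k\ge1}\big(b_k(f_+)+b_k(f_-)\big)z^{-k/2}\Big).
\]
\end{prop}

\begin{proof}
Near $p_\pm$ we have $\nu\,ds=(f_\pm',\pm1)\,dx$. Take $X=(0,1)$ in \eqref{TWIST}. By \eqref{TAU}, $c_k(f_+)=c_k(f_-)$ for $k\ge2$. Any even polynomial $f_+=O(x^2)$ occurs together with $f_-=0$ for some smooth mirror symmetric domain. Hence $c_k(f)=c_k(0)=0$ for all even $f$ and all $k\ge2$.

Now take $X=(x,y)$. Then $(X\cdot\nu)\,ds$ equals $(xf_-'-f_-)\,dx$ near $p_-$ and $(\ell+xf_+'-f_+)\,dx$ near $p_+$. The term $\ell c_1(f_+)$ is annihilated by $\partial_z^2$, and the other terms give the stated expansion.
\end{proof}

\subsection{The linear and quadratic terms}

\begin{prop}\label{BCOEF}
For either boundary condition and all $a,b\ge1$, the monomial $f_{2a}$ occurs in $b_{2a-1}$, and $f_{2a}f_{2b}$ occurs in $b_{2a+2b-2}$.
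\end{prop}

\begin{proof}
Set $z=1$. Since $\gamma=1$ up to terms of degree two in $f$, for $n=0,1$ we have $\mathsf t^{[n]}=G^{[n]}$ in the Dirichlet case and $\mathsf t^{[n]}=M^{[n]}+\partial M^{[n]}\partial$ in the Neumann case. Write $\mathsf t^{[1]}_g$ for the linear expression $\mathsf t^{[1]}$ with a function $g$ in place of $f$. The linear and quadratic parts of $\sum_kb_k$ are
\begin{equation}\label{PARTS}
\sum_m(m-1)f_m\,\tau\big(x^m\mathsf t^{[0]}\big),\qquad
\sum_{m,n}(m-1)f_mf_n\,\tau\big(x^m\mathsf t^{[1]}_{x^n}\big).
\end{equation}
We compute them from the formal power series
\[
\Gamma_1=2\tau\big(e^{2iux}\mathsf t^{[0]}\big),\qquad
\Gamma_2=2\tau\big(e^{2iux}\mathsf t^{[1]}_{\exp(2ivx)}\big).
\]
Put $U=-u^2$ and $V=-v^2$. The coefficient of $U^a$ in $\Gamma_1$ is a positive multiple of $\tau(x^{2a}\mathsf t^{[0]})$. The coefficient of $U^aV^b$ in $\Gamma_2$ is a positive multiple of $\tau(x^{2a}\mathsf t^{[1]}_{x^{2b}})$.

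For symbols $h_1,h_2$ independent of $x$, the composition law and \eqref{TAU} give
\begin{equation}\label{SHIFT}
2\tau\big(e^{2iux}\,h_1\,e^{2ivx}\,h_2\big)=h_1(v-u)\,h_2(-u-v).
\end{equation}
Taking $v=0$, we find
\[
\Gamma_1=(1-U)^{1/2}\quad\text{(Dirichlet)},\qquad
\Gamma_1=(1+U)(1-U)^{-1/2}\quad\text{(Neumann)}.
\]
No Taylor coefficient of either function vanishes. This proves the first assertion.

The two arguments in \eqref{SHIFT} have the product $V-U$, and
\[
\rho:=\omega(v-u)\,\omega(-u-v)=\big((1-U-V)^2-4UV\big)^{1/2}.
\]
Define $W$ by $\rho=1-U-V-2W$. Then $W$ has no constant term, and
\[
W=UV+(U+V)W+W^2 .
\]
Solving this equation degree by degree shows that the coefficients of $W$ are at least those of $UV/(1-U-V)$. So they are non-negative, and that of $U^aV^b$ is positive for all $a,b\ge1$. (They are the Narayana numbers.)

By Lemma \ref{EXPAND} and \eqref{SHIFT}, in the Dirichlet case
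\[
\Gamma_2=\rho-(1-U+V)=-2V-2W .
\]
In the Neumann case we use $1-(U-V)^2=2(1-U-V)-\rho^2$ and obtain
\[
\Gamma_2=(1+U-V)\Big(\frac{1-U+V}{\rho}-1\Big)=2V+2W+\frac{4W}{1-U-V-2W}.
\]
Thus the coefficients of $U^aV^b$ with $a,b\ge1$ are all negative in the first case and all positive in the second. In particular, the contributions of $(m,n)=(2a,2b)$ and $(2b,2a)$ to \eqref{PARTS} cannot cancel.
\end{proof}

\begin{rema}
The unit disc provides a check. For the Dirichlet condition and even $f$, the formulas give $b_1=-f_2/8$ and $b_2=-f_2^2/4$. On the disc, $\ell=2$ and $f_2=\frac12$. Only radial eigenfunctions contribute to $Z$, so $-4Z=\partial_z^2(\mu I_0'(\mu)/I_0(\mu))$ with $\mu=z^{1/2}$. The Bessel expansion
\[
\frac{\mu I_0'(\mu)}{I_0(\mu)}=\mu-\frac12-\frac1{8\mu}-\frac1{8\mu^2}+O(\mu^{-3})
\]
agrees with Proposition \ref{ZEXP}.
\end{rema}

\section{Proofs of Theorems \ref{TWO} and \ref{RIGID}}

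\subsection{Proof of Theorem \ref{TWO}}

By Proposition \ref{ZEXP}, the two spectra determine $F_k=b_k(f_+)+b_k(f_-)$ for every $k\ge1$. Write the coefficient of $x^{2a}$ in $f_\pm$ as $\alpha_a\pm\beta_a$. Then $F_k$ is a polynomial of weight $k$ in $(\alpha,\beta)$, and it is even in $\beta$. The coefficients of $\alpha_a$ and $\beta_a\beta_b$ in $F_k$ are twice those of $f_{2a}$ and $f_{2a}f_{2b}$ in $b_k$. By Proposition \ref{BCOEF}, Lemma \ref{ALGEBRA} applies with $\delta=1$. So the spectra determine $\alpha$ and $\pm\beta$, that is, the unordered pair of Taylor series. In the analytic case either series determines the domain, as in Section \ref{PROOF1}. \qed

\subsection{Parity along an isospectral deformation}

It remains to show that an isospectral deformation preserves each of the two spectra. As in \cite{HZ20}, we follow a multiple eigenvalue by means of its Riesz projector.

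\begin{lem}\label{PARITY}
The even and odd spectra are constant along a continuous isospectral deformation through mirror symmetric domains.
\end{lem}

\begin{proof}
Pull back $(1-\Delta_{\Omega_t})^{-1}$ to $L^2(\Omega_0)$ by $\Phi_t$. The resulting operator solves a coercive variational problem on the fixed space $H_0^1(\Omega_0)$ or $H^1(\Omega_0)$, with coefficients that depend continuously on $t$ in $L^\infty$. It is therefore norm continuous in $t$. Its spectrum is fixed, so the finite rank Riesz projector $\Pi_t$ that belongs to an eigenvalue $\lambda^2$ of $-\Delta_{\Omega_t}$ is also norm continuous.

The operator $R_t$ of composition with $\Phi_t^{-1}R\,\Phi_t$ is strongly continuous in $t$. Hence $\tr(R_t\Pi_t)$ is continuous. This trace is the even multiplicity of $\lambda^2$ minus its odd multiplicity, so it is constant. The sum of the two multiplicities is constant as well.
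\end{proof}

Theorem \ref{RIGID} follows from Lemma \ref{PARITY} and Theorem \ref{TWO}. \qed

\begin{thebibliography}{CdV84}

\bibitem[BFK]{BFK} D. Burghelea, L. Friedlander and T. Kappeler, \emph{Meyer--Vietoris type formula for determinants of elliptic differential operators}, J. Funct. Anal. 107 (1992), 34--65.

\bibitem[BCDS]{BCDS} P. Buser, J. Conway, P. Doyle and K.-D. Semmler, \emph{Some planar isospectral domains}, Internat. Math. Res. Notices (1994), 391--400.

\bibitem[CdV82]{CdV82} Y. Colin de Verdi\`ere, \emph{Pseudo-laplaciens I}, Ann. Inst. Fourier 32 (1982), 275--286.

\bibitem[CdV84]{CdV84} Y. Colin de Verdi\`ere, \emph{Sur les longueurs des trajectoires p\'eriodiques d'un billard}, in G\'eom\'etrie symplectique et de contact, Hermann, Paris, 1984, 122--139.

\bibitem[CG]{CG} Y. Colin de Verdi\`ere and V. Guillemin, \emph{A semi-classical inverse problem I: Taylor expansions}, in Geometric Aspects of Analysis and Mechanics, Progr. Math. 292, Birkh\"auser, 2011, 81--95.

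\bibitem[CS]{CS} W. Craig and C. Sulem, \emph{Numerical simulation of gravity waves}, J. Comput. Phys. 108 (1993), 73--83.

\bibitem[DKW]{DKW} J. De Simoi, V. Kaloshin and Q. Wei, \emph{Dynamical spectral rigidity among $\mathbb Z_2$-symmetric strictly convex domains close to a circle}, Ann. of Math. 186 (2017), 277--314.

\bibitem[Do]{Do} H. Donnelly, \emph{Spectrum and the fixed point sets of isometries I}, Math. Ann. 224 (1976), 161--170.

\bibitem[FKX]{FKX} S. Fan, S.-L. Kong and Y. Xi, \emph{Hidden symmetries and echolocation}, arXiv:2611.20007.

\bibitem[Gi]{Gi} P. Gilkey, \emph{Invariance Theory, the Heat Equation, and the Atiyah--Singer Index Theorem}, 2nd ed., CRC Press, 1995.

\bibitem[GWW]{GWW} C. Gordon, D. Webb and S. Wolpert, \emph{Isospectral plane domains and surfaces via Riemannian orbifolds}, Invent. Math. 110 (1992), 1--22.

\bibitem[HZ12]{HZ12} H. Hezari and S. Zelditch, \emph{$C^\infty$ spectral rigidity of the ellipse}, Anal. PDE 5 (2012), 1105--1132.

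\bibitem[HZ20]{HZ20} H. Hezari and S. Zelditch, \emph{Eigenfunction asymptotics and spectral rigidity of the ellipse}, arXiv:2006.16685.

\bibitem[HZ21]{HZ21} H. Hezari and S. Zelditch, \emph{Centrally symmetric analytic plane domains are spectrally determined in this class}, arXiv:2104.08534.

\bibitem[HZ22]{HZ22} H. Hezari and S. Zelditch, \emph{One can hear the shape of ellipses of small eccentricity}, Ann. of Math. 196 (2022), 1083--1134.

\bibitem[KKL]{KKL} A. Katchalov, Y. Kurylev and M. Lassas, \emph{Inverse Boundary Spectral Problems}, Chapman \& Hall/CRC, 2001.

\bibitem[Ko]{Ko} I. Koval, \emph{Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse}, arXiv:2111.12171.

\bibitem[LU]{LU} J. Lee and G. Uhlmann, \emph{Determining anisotropic real-analytic conductivities by boundary measurements}, Comm. Pure Appl. Math. 42 (1989), 1097--1112.

\bibitem[OPS]{OPS} B. Osgood, R. Phillips and P. Sarnak, \emph{Moduli space, heights and isospectral sets of plane domains}, Ann. of Math. 129 (1989), 293--362.

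\bibitem[Re]{Re} F. Rellich, \emph{Darstellung der Eigenwerte von $\Delta u+\lambda u=0$ durch ein Randintegral}, Math. Z. 46 (1940), 635--636.

\bibitem[Sa]{Sa} P. Sarnak, \emph{Determinants of Laplacians; heights and finiteness}, in Analysis, et cetera, Academic Press, 1990, 601--622.

\bibitem[\v Se]{Se} P. \v Seba, \emph{Wave chaos in singular quantum billiard}, Phys. Rev. Lett. 64 (1990), 1855--1858.

\bibitem[WWX]{WWX} X. Wang, E. Wyman and Y. Xi, \emph{Hearing the shape of a drum by knocking around}, preprint.

\bibitem[WX]{WX} E. Wyman and Y. Xi, \emph{Can you hear your location on a manifold?}, preprint, 2023.

\bibitem[Z09]{Z09} S. Zelditch, \emph{Inverse spectral problem for analytic domains, II: $\mathbb Z_2$-symmetric domains}, Ann. of Math. 170 (2009), 205--269.

\end{thebibliography}

\end{document}
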